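\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Zhat}{{\widehat{\Z}}}
\newcommand{\kk}{{\mathbf k}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\qq}{{\mathfrak q}}
\newcommand{\rr}{{\mathfrak r}}
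\newcommand{\Ubar}{{\overline{U}}}
\newcommand{\et}{\textrm{\normalfont \'et}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Norm}{Norm}
\numberwithin{equation}{section}
\newcommand{\defi}[1]{\textsf{#1}}

\title{Insufficiency of the \'etale-Brauer obstruction for ruled and elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Balestrieri, Berg, Manes, Park, and Viray showed that on Enriques surfaces the \'etale-Brauer obstruction to the Hasse principle is stronger than the Brauer-Manin obstruction. We show that the stronger obstruction is itself insufficient on both sides of Kodaira dimension $0$. Over every number field, we construct a surface of Kodaira dimension $1$ with $p_g=q=0$, and a conic bundle over an elliptic curve, each having a nonempty \'etale-Brauer set and no rational point. With the examples of general type due to Harpaz and Skorobogatov, this proves insufficiency for surfaces in every Kodaira dimension other than $0$.

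The results are unconditional. The first construction hides an element of a Tate-Shafarevich group from the Brauer groups of all \'etale covers. The second uses infinite descent on an elliptic curve of positive rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, projective, geometrically integral variety over a number field $k$. The work of Manin~\cite{Manin} and Skorobogatov~\cite{Sko99} places two sets between the rational points and the adelic points of $X$:
\[
X(k)\subset X(\A_k)^{\et,\Br}\subset X(\A_k)^{\Br}\subset X(\A_k).
\]
The \defi{Brauer-Manin set} $X(\A_k)^{\Br}$ consists of the adelic points orthogonal to $\Br X$, and the \defi{\'etale-Brauer set} $X(\A_k)^{\et,\Br}$ imposes the same condition on all finite \'etale covers. One would like to know for which kinds of variety
\begin{equation}\label{eq:sufficient}
X(\A_k)^{\et,\Br}\neq\emptyset\quad\Longrightarrow\quad X(k)\neq\emptyset.
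\end{equation}

For surfaces, it is natural to organize this question by Kodaira dimension. In Kodaira dimension $0$ the \'etale covers cannot be omitted. Skorobogatov~\cite{Sko99} proved this for bielliptic surfaces, and Balestrieri, Berg, Manes, Park, and Viray~\cite{BBMPV}, completing work of V\'arilly-Alvarado and Viray~\cite{VAV}, proved it for Enriques surfaces. Once the covers are included, \eqref{eq:sufficient} is expected in Kodaira dimension $0$: it would follow from the finiteness of Tate-Shafarevich groups and Skorobogatov's conjecture on K3 surfaces~\cite{Sko09}. Colliot-Th\'el\`ene and Sansuc have conjectured it for geometrically rational surfaces.

The first counterexample to~\eqref{eq:sufficient} was a threefold found by Poonen~\cite{Poonen}. Harpaz and Skorobogatov~\cite{HS} then gave surfaces of general type over every number field. Colliot-Th\'el\`ene, P\'al, and Skorobogatov~\cite{CTPS} used the real places of a real quadratic field to produce a conic bundle over an elliptic curve of rank $0$, and Berg and Nakahara~\cite{BN} gave a conic bundle whose base has positive rank. All of these surfaces are irregular. Smeets~\cite{Smeets} found examples with trivial Albanese variety in higher dimension. To our knowledge, no counterexample was known among surfaces of Kodaira dimension $1$, among surfaces with $q=0$, or among geometrically ruled surfaces over $\Q$.

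Our main result settles every Kodaira dimension but one.

\begin{theorem}\label{thm:Main}
Let $k$ be any number field and let $\kappa\in\{-\infty,1,2\}$. There is a smooth projective surface $X/k$ of Kodaira dimension $\kappa$ with $X(\A_k)^{\et,\Br}\neq\emptyset$ and $X(k)=\emptyset$.
\end{theorem}

The case $\kappa=2$ is~\cite{HS}. For $\kappa=1$ we use close relatives of Enriques surfaces. Geometrically, an Enriques surface is an elliptic surface with $p_g=q=0$ and two double fibers. With four double fibers, \eqref{eq:sufficient} fails.

\begin{theorem}\label{thm:Elliptic}
Let $k$ be a number field and let $\nu\geq1$. There is a minimal surface $X/k$ of Kodaira dimension $1$, with $q=0$, $p_g=\nu-1$, and a genus $1$ fibration over $\PP^1$ having four double fibers, such that
\[
X(\A_k)^{\et,\Br}\neq\emptyset\quad\textup{and}\quad X(k)=\emptyset.
\]
For $k=\Q$ and $p_g=0$, one may take the minimal model of
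\begin{equation}\label{eq:Example}
2(1+t^4)(1-3t^2)\,w^2=(1+t^4)^2x^4-161.
\end{equation}
\end{theorem}

For $\kappa=-\infty$ we prove the following.

\begin{theorem}\label{thm:Ruled}
Let $A$ be an elliptic curve of positive rank, without complex multiplication, over a number field $k$. Assume that for every $n$ the points of order $n$ on $A$ form a single Galois orbit. Then there is a conic bundle $W\to A$ such that
\[
W(\A_k)^{\et,\Br}\neq\emptyset\quad\textup{and}\quad W(k)=\emptyset.
\]
Such curves $A$ exist over every number field.
\end{theorem}

\begin{remark}
We do not decide~\eqref{eq:sufficient} for Enriques or K3 surfaces, or for any other class of surfaces with finite fundamental group. Both constructions need an infinite tower of \'etale covers.
\end{remark}

\subsection*{Strategy and outline}
In both constructions the \'etale covers are governed by multiplication maps on an elliptic curve. Section~\ref{sec:Tower} explains how to recognize points of the \'etale-Brauer set in that setting. As in~\cite{CTPS}, Kummer theory gives control over the whole tower.

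The surfaces of Theorem~\ref{thm:Elliptic} are introduced in~\S\ref{sec:Geometry}. As in~\cite{Sko99, Poonen}, a curve with finitely many rational points confines $X(k)$ to finitely many fibers. One of these is a genus $1$ curve $C$ that fails the Hasse principle because of a Brauer class. The main step, in~\S\ref{sec:Brauer}, shows that no \'etale cover of $X$ detects this failure. The reason is that the obstructing class is ramified at a place where the base of the fibration has good reduction. We choose the parameters in~\S\ref{sec:ProofElliptic}.

Theorem~\ref{thm:Ruled} is proved in~\S\ref{sec:ProofRuled}. The conic bundle degenerates over torsion points, and reciprocity forces the image of any rational point to be divisible by arbitrarily high powers of a prime $p$. This rules out all rational points, but not all profinite multiples of a point of $A(k)$. The use of quadratic reciprocity on values of division polynomials goes back to~\cite{CZ, BLRN}, and profinite multiples appear as adelic points in~\cite{HV}.

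\subsection*{General notation}
Throughout, $k$ is a number field with algebraic closure $\bar k$ and absolute Galois group $G_k$, and a bar denotes base change to $\bar k$. For a finite place $v$, we also write $v$ for the normalized valuation, and we write $\calO_v$ and $\F_v$ for the ring of integers and the residue field of $k_v$. The place is \defi{odd} if $v\nmid2$. The Hilbert symbol is $(\ ,\ )_v$. We use $\kk(\cdot)$ for function fields and residue fields. Cohomology is \'etale. A class in $\Br X$ is \defi{constant} if it comes from $\Br k$, and \defi{locally constant} if it becomes constant over every $k_v$. By definition,
\[
X(\A_k)^{\et,\Br}=\bigcap_{f\colon Z\to X}\ \bigcup_{\tau\in\HH^1(k,G)}f^\tau\big(Z^\tau(\A_k)^{\Br}\big),
\]
where $f$ runs over the torsors under finite $k$-groups $G$. This set is functorial in $X$.

\section{Adelic points in a tower of isogenies}\label{sec:Tower}

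\begin{lemma}\label{lem:Tower}
Let $Y$ be a smooth, projective, geometrically integral variety, and let $Y\to B$ be a morphism to an elliptic curve that induces an isomorphism on geometric fundamental groups. Let $y\in Y(\A_k)$. Suppose that for each $n\geq1$ there is a point $b_n\in B(k)$ such that $y$ lifts to $Y_n(\A_k)^{\Br}$, where $Y_n$ is the pullback of $Y$ along $b\mapsto nb+b_n$. Then $y\in Y(\A_k)^{\et,\Br}$.
\end{lemma}

\begin{proof}
Let $Z\to Y$ be a torsor under a finite $k$-group. The covers $\overline{Y}_n$ are connected, and they are cofinal among the connected finite \'etale covers of $\overline{Y}$. So for some $n$ the torsor $Z\times_YY_n$ is geometrically trivial, and hence is the pullback of a torsor $\tau$ over $k$. This gives a $Y$-morphism $Y_n\to Z^\tau$, and therefore a lift of $y$ to $Z^\tau(\A_k)^{\Br}$.
\end{proof}

The next lemma is a standard consequence of local duality.

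\begin{lemma}\label{lem:Duality}
Let $C/k$ be a genus $1$ curve with $C(\A_k)\neq\emptyset$, and let $I\subset\Br C$ be a subgroup. If the locally constant classes in $I$ are orthogonal to $C(\A_k)$, then some adelic point of $C$ is orthogonal to all of $I$.
\end{lemma}

\begin{proof}
Let $E$ be the Jacobian of $C$, and let $I_0\subset I$ be the subgroup of locally constant classes. Since $\Br C_{k_v}/\Br k_v=\HH^1(k_v,E)$, the group $I/I_0$ embeds in $\bigoplus_v\HH^1(k_v,E)$. Pairing with a point $c\in C(\A_k)$ defines a character of $I/I_0$, which we extend to the direct sum. Translating $c$ by $e\in\prod_vE(k_v)$ changes this character, up to sign, by the Tate pairing with $e$~\cite{Lichtenbaum}. By local duality~\cite[I.3.4, I.3.7]{Milne}, every character of the direct sum is given by some $e$. So a translate of $c$ is orthogonal to $I$.
\end{proof}

We use Kummer theory in the following form, due to Bashmakov, Ribet, and Bertrand.

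\begin{theorem}[{\cite[Thm.~1]{Bertrand}}]\label{thm:Kummer}
Let $B$ be an elliptic curve over a number field $k$, and let $P_1,\dots,P_\rho\in B(k)$ be linearly independent over $\operatorname{End}\overline{B}$. The action of $\Gal(\bar k/k(B_{\mathrm{tors}}))$ on the division points of the $P_i$ has open image in $\prod_\ell(T_\ell B)^\rho$.
\end{theorem}

In particular, the image contains the entire factor $(T_\ell B)^\rho$ for all large primes $\ell$.

\section{Geometry of the elliptic surfaces}\label{sec:Geometry}

Fix $a,m\in k^\times$ and polynomials $g,h\in k[t]$ of degrees $4$ and $2\nu$, with $gh$ separable and $g(0)=h(0)=1$. Let $B$ be the elliptic curve $y^2=g(t)$ with origin $O=(0,1)$, and let $\Sigma\subset B$ be the zero locus of $h$. Let $\pi\colon Y\to B$ be the relatively minimal genus $1$ fibration whose generic fiber is
\[
a\,h(t)\,w^2=x^4-mz^4\quad\subset\PP(1,1,2).
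\]
The poles of $h$ have even order, so $\pi$ is smooth over $B\setminus\Sigma$. Its fiber over $O$ is
\[
C\colon\ aw^2=x^4-mz^4.
\]
Near a point of $\Sigma$, the model $w_1^2=ah(x^4-mz^4)$ has four nodes, and resolving them gives a fiber of type $\mathrm{I}_0^*$. The central component of this fiber is the line with coordinates $(x:z)$.

The involution $\iota\colon(t,y,x,z,w)\mapsto(t,-y,-x,z,-w)$ extends to $Y$ by minimality. It preserves only the four fibers over $y=0$, and it has no fixed points on them. So $X:=Y/\iota$ is smooth and $Y\to X$ is \'etale. In terms of the invariants $x/y$ and $w/y$, which we rename $x$ and $w$, the generic fiber of $X\to\PP^1_t$ is
\begin{equation}\label{eq:X}
a\,g(t)h(t)\,w^2=g(t)^2x^4-mz^4.
\end{equation}
(If $g$ and $h$ were both quadratic, this equation would define an Enriques surface.)

\begin{prop}\label{prop:Geometry}
The map $\pi$ induces an isomorphism on geometric fundamental groups. The surface $X$ is minimal of Kodaira dimension $1$, with $q=0$ and $p_g=\nu-1$.
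\end{prop}

\begin{proof}
The first claim holds for any elliptic surface with positive Euler number and no multiple fibers~\cite[Ch.~II, Thm.~2.3]{FM}. Since $B/\iota=\PP^1$, it follows that $q(X)=0$. The nonsmooth geometric fibers of $X\to\PP^1$ are four doubled smooth curves and $2\nu$ fibers of type $\mathrm{I}_0^*$. Hence $X$ has Euler number $12\nu$ and $\chi(\calO_X)=\nu$. By the canonical bundle formula, $K_X$ is numerically $\nu-2+4\cdot\frac12=\nu$ times a fiber.
\end{proof}

We also need descent by $2$-isogeny~\cite[Prop.~X.4.9]{Silverman}. Put
\[
E\colon y^2=x^3+4a^2mx,\qquad E'\colon y^2=x^3-a^2mx,
\]
and let $\varphi\colon E\to E'$ be the isogeny with kernel generated by $(0,0)$. On each curve the point $(0,0)$ gives a map from $k^\times/k^{\times2}=\HH^1(k,\Z/2\Z)$ to the Weil-Ch\^atelet group. These maps send $u$ to the torsors
\[
C_u\colon uw^2=u^2x^4-a^2mz^4\quad\textup{and}\quad C'_u\colon uw^2=u^2x^4+4a^2mz^4
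\]
under $E$ and $E'$, respectively. Thus $C\cong C_a$. Replacing $a$ by $ah$, we see that the Jacobian of the generic fiber of $\pi$ is the quadratic twist of $E$ by $h$, and that the class of the generic fiber is the image of $ah$.

\section{Brauer classes on the \'etale covers of $Y$}\label{sec:Brauer}

Let $Y_n\to B$ be the pullback of $\pi$ along multiplication by $n$, and set $\Sigma_n:=[n]^{-1}\Sigma$ and $U_n:=B\setminus\Sigma_n$. The fiber of $Y_n$ over $O$ is again $C$. We continue to write $h$ for the pullback of $h$. This section proves the following theorem.

\begin{theorem}\label{thm:Criterion}
Assume that $C(\A_k)\neq\emptyset$, and that there is a finite set $T$ of odd places satisfying the following conditions.
\begin{enumerate}
\item For each $v\in T$, the polynomial $gh$ lies in $\calO_v[t]$ and has separable reduction of the same degree. Moreover, $m$ has odd valuation at some $\pp\in T$.
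\item Let $\ell$ be the residue characteristic of a place in $T$. For all $n$ prime to $\ell$ and all $j\geq1$, the map $\Sigma_{\ell^jn}\to\Sigma_n$ is bijective on closed points.
\item Let $u\in k^\times/k^{\times2}$ have even valuation at every place in $T$. If $C_u(\A_k)\neq\emptyset$, then $u\in\{1,a\}$. If $C'_u(\A_k)\neq\emptyset$, then $u=1$.
\end{enumerate}
Then $X(\A_k)^{\et,\Br}\neq\emptyset$.
\end{theorem}

We assume these hypotheses for the rest of the section. The theorem will follow from a statement about individual Brauer classes.

\begin{prop}\label{prop:Key}
Let $\calA\in\Br Y_n$ have $2$-power order. If $\calA|_C$ is locally constant, then it is constant.
\end{prop}

We prove this in \S\S\ref{sec:Cocycle}--\ref{sec:Unramified}. Let $\calE$ and $\calE'$ be the elliptic schemes over $U_n$ obtained by twisting $E$ and $E'$ by $h$, and put $\calM:=\calE[2^\infty]$ and $\calM':=\calE'[2^\infty]$. There is an exact sequence
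\begin{equation}\label{eq:Isogeny}
0\to\Z/2\Z\to\calM\xrightarrow{\ \varphi\ }\calM'\to0.
\end{equation}
For a class $\xi$ with coefficients in $\Z/2\Z$, we write $[\xi]$ for its image with coefficients in $\calM$. For a closed point $\sigma\in\Sigma_n$, let $K_\sigma$ be the completion of $\kk(B)$ at $\sigma$.

\subsection{The cohomology class attached to $\calA$}\label{sec:Cocycle}

\begin{lemma}\label{lem:Cocycle}
There is a class $\eta\in\HH^1(U_n,\calM)$ such that
\begin{enumerate}
\item[(a)] $\eta(O)\in\HH^1(k,E[2^\infty])$ and $\calA|_C$ have the same image in $\HH^1(k,\Pic\overline{C})$, and
\item[(b)] for each closed point $\sigma\in\Sigma_n$, the restriction of $\eta$ to $K_\sigma$ is $0$ or $[ah]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V\subset Y_n$ be the preimage of $U_n$. The second higher direct image of $\G_m$ along the smooth proper curve $V\to U_n$ vanishes~\cite[Cor.~3.2]{Grothendieck}. So the Leray spectral sequence gives a map $\Br V\to\HH^1(U_n,\Pic_{V/U_n})$, compatible with base change. Consider the sequence $0\to\calE\to\Pic_{V/U_n}\to\Z\to0$. As $\HH^1(U_n,\Z)=0$, the image of $\calA$ lifts to $\HH^1(U_n,\calE)$. The lift is unique up to the class of $V$, which is killed by $2$, so it has $2$-power order. By the Kummer sequence it comes from some $\eta\in\HH^1(U_n,\calM)$, and this class satisfies (a).

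Let $R$ be the valuation ring of $K_\sigma$, let $Y_R$ be the base change of $Y_n$ to $R$, and let $F$ be its reduced special fiber. For $N$ a power of $2$, proper base change gives $\HH^2(Y_R,\mu_N)=\HH^2(F,\mu_N)$. Since $F$ is geometrically simply connected, the sequence
\[
\HH^2(\kk(\sigma),\mu_N)\to\HH^2(F,\mu_N)\to\HH^2(\overline{F},\mu_N)^{G_{\kk(\sigma)}}
\]
is exact. The last group is the free $\Z/N\Z$-module on the irreducible components of $F$. Each component is a projective line over its field of constants, so this group is generated by classes of smooth closed points of $F$. These lift to divisors on $Y_R$. Hence $(\Br Y_R)[N]$ comes from $\Br R$, and $\calA$ is constant on the fiber over $K_\sigma$.

It follows that the image of $\eta$ in $\HH^1(K_\sigma,\calE)$ is a multiple of the class of that fiber, which is the image of $[ah]$. Finally, $\calE$ has additive reduction at $\sigma$ and $\kk(\sigma)$ has characteristic $0$, so $\calE(K_\sigma)$ has a divisible subgroup of finite index. Thus $\calE(K_\sigma)\otimes\Q_2/\Z_2=0$, and $\HH^1(K_\sigma,\calM)\to\HH^1(K_\sigma,\calE)$ is injective. This proves (b).
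\end{proof}

The kernel of $\HH^1(k,E)\to\HH^1(k,\Pic\overline{C})$ is generated by the class of $C$, and the same holds over each $k_v$. Since $C(\A_k)\neq\emptyset$ and $\calA|_C$ is locally constant, we obtain a third property:
\begin{enumerate}
\item[(c)] \emph{the image of $\eta(O)$ in $\HH^1(k,E)$ is everywhere locally trivial.}
\end{enumerate}
To prove Proposition~\ref{prop:Key}, it suffices to show that (b) and (c) imply $\eta(O)\in\{0,[a]\}$.

\subsection{Reduction to a level prime to $T$}

\begin{lemma}\label{lem:Level}
Let $\ell$ be the residue characteristic of a place in $T$, and write $n=\ell^jn'$ with $\ell\nmid n'$. Then the pullback map $\HH^1(U_{n'},\calM)\to\HH^1(U_n,\calM)$ is an isomorphism.
\end{lemma}

\begin{proof}
The cover $f\colon U_n\to U_{n'}$ has odd degree, so $f_*\Z_2=\Z_2\oplus\calN$, where $\calN$ is the kernel of the trace. We must show that $\HH^1(U_{n'},\calM\otimes\calN)=0$. Because $\calE[2]$ has a nonzero section, the monodromy group of $\calM$ is a pro-$2$ group. So $\calM$ is a union of iterated extensions of $\Z/2\Z$, and it suffices to show that $\HH^1(U_{n'},\calN/2)=0$.

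Since $\HH^0(\Ubar_{n'},\calN/2)=0$, this group embeds in the group of Galois-invariant classes of trace zero in $\HH^1(\Ubar_n,\Z/2\Z)$. The residues of such a class form a Galois-invariant function $\Sigma_n(\bar k)\to\Z/2\Z$ whose sum over each fiber of $\Sigma_n(\bar k)\to\Sigma_{n'}(\bar k)$ is zero. By condition (2), the function is constant on these fibers. The fibers have odd size, so the function vanishes and the class lies in $\HH^1(\overline{B},\Z/2\Z)$. The trace of an isogeny of odd degree is injective on that group, so the class is zero.
\end{proof}

Property (c) is unchanged when $\eta$ descends to $U_{n'}$, and so is (b), because restriction along an extension of odd degree is injective on $2$-primary cohomology. We may therefore assume that $n$ is a unit at every $v\in T$. By condition (1), the curve $B$ has a smooth proper model over $\calO_v$ for each such $v$, and in this model the closure of $\Sigma_n\cup\{O\}$ is finite \'etale over $\calO_v$. In particular, the splitting field $L$ of $\Sigma_n$ is unramified at $T$. As $m$ has odd valuation at $\pp$, we conclude that
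\begin{equation}\label{eq:TwoTorsion}
E'(L)[2]=\langle(0,0)\rangle.
\end{equation}

\subsection{Vanishing of $\varphi(\eta)$}

\begin{lemma}\label{lem:Vanishing}
We have $\varphi(\eta)=0$ in $\HH^1(U_n,\calM')$.
\end{lemma}

\begin{proof}
Let $\calL$ be the twist of the constant sheaf $\Z_2$ by the quadratic character attached to $h$. Since $\Ubar_n$ is an affine curve,
\[
\HH^1(\Ubar_n,\calM)=\HH^1(\Ubar_n,\calL)\otimes E[2^\infty].
\]
The sheaf $\calL$ extends to a lisse sheaf, tame at the boundary, on the model of $U_n$ over $\calO_\pp$. By specialization of the prime-to-$\pp$ fundamental group~\cite[Exp.~XIII]{SGA1}, an inertia group at $\pp$ acts trivially on the first factor. The curve $E$ is the quartic twist of $y^2=x^3+x$ by $4a^2m$, which has odd valuation at $\pp$. So some element of inertia acts on the second factor as an automorphism $i$ of $\overline{E}$ of order $4$. The geometric class of $\eta$ is Galois invariant, so it is killed by $1-i$. The isogenies $1-i$ and $\varphi$ have the same kernel, and hence $\varphi(\eta)$ is geometrically trivial.

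Thus $\varphi(\eta)$ comes from a class $\gamma$ in $\HH^1(k,\HH^0(\Ubar_n,\calM'))=\HH^1(k,E'[2])$. Let $\sigma\in\Sigma_n$. The inertia group of $K_\sigma$ acts on $\calM'$ through $\{\pm1\}$, with invariants $E'[2]$. So the inflation map $\HH^1(\kk(\sigma),E'[2])\to\HH^1(K_\sigma,\calM')$ is injective, and (b) shows that $\gamma$ vanishes over $\kk(\sigma)$. By~\eqref{eq:TwoTorsion}, the class $\gamma$ comes from a homomorphism $\Gal(L/k)\to\langle(0,0)\rangle$. The corresponding $u\in k^\times/k^{\times2}$ has even valuation at $T$, and $C'_u(\A_k)\neq\emptyset$ by (c). Condition (3) gives $u=1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:Key}}\label{sec:Unramified}
By Lemma~\ref{lem:Vanishing}, we have $\eta=[\xi]$ with $\xi\in\HH^1(U_n,\Z/2\Z)$. Fix a closed point $\sigma\in\Sigma_n$. Adding $[ah]$ to $\eta$ if necessary, which preserves (c) and changes $\eta(O)$ by $[a]$, we may assume that $\eta$ vanishes over $K_\sigma$. By~\eqref{eq:TwoTorsion}, every section of $\calM'$ over $K_\sigma$ extends to $U_n$. So after changing $\xi$ by a coboundary for~\eqref{eq:Isogeny}, we may assume that $\xi$ itself vanishes over $K_\sigma$.

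Represent $\xi$ by a function $f\in\kk(B)^\times$. Let $v\in T$, let $\varpi$ be a uniformizer of $\calO_v$, and let $\delta$ be the order of $f$ along the special fiber of the smooth model of $B$. The horizontal part of the divisor of $f$ is even away from the closure of $\Sigma_n\setminus\{\sigma\}$, which does not meet the closures of $\sigma$ and $O$. The local rings of the model are factorial. So at each closed point on the closure of $\sigma$ or $O$, the function $f$ is the product of $\varpi^\delta$, a unit, and a square. Since $f$ is a square in $K_\sigma$ and $\kk(\sigma)$ is unramified at $v$, the integer $\delta$ is even. Therefore $\xi(O)$ has even valuation at $v$.

By (c), the curve $C_{\xi(O)}$ is everywhere locally soluble. Condition (3) now gives $\xi(O)\in\{1,a\}$, as required. \qed

\subsection{Proof of Theorem~\ref{thm:Criterion}}
Let $I\subset\Br C$ be the union of the images of the groups $\Br Y_n$. The union is directed, so $I$ is a subgroup. The locally constant classes of $2$-power order in $I$ are constant, by Proposition~\ref{prop:Key}. Those of odd order are orthogonal to $C(\A_k)$, because $C$ has a zero-cycle of degree $2$. By Lemma~\ref{lem:Duality}, some point of $C(\A_k)$ is orthogonal to $I$. It defines a point of $Y_n(\A_k)^{\Br}$ for every $n$, and all of these lie over the same point of $Y(\A_k)$. By Lemma~\ref{lem:Tower} and Proposition~\ref{prop:Geometry}, that point belongs to $Y(\A_k)^{\et,\Br}$. Its image belongs to $X(\A_k)^{\et,\Br}$. \qed

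\section{Proof of Theorem~\ref{thm:Elliptic}}\label{sec:ProofElliptic}

In view of Proposition~\ref{prop:Geometry}, we must find $a,m,g,h$ that satisfy the hypotheses of Theorem~\ref{thm:Criterion} and give $X(k)=\emptyset$. Let $G(t_0,t_1)$ and $H(t_0,t_1)$ be the homogenizations of $g$ and $h$, where $t=t_1/t_0$. By~\eqref{eq:X}, the fiber of $X$ over a point with $GH\neq0$ is
\begin{equation}\label{eq:Fiber}
aGH\,w^2=G^2x^4-mz^4.
\end{equation}
The polynomial $gh$ will have no roots in $k$, so only these fibers can contain rational points.

\subsection{Diagonal quartic curves}
The first lemma follows by comparing valuations.

\begin{lemma}\label{lem:Valuations}
Let $v$ be a finite place, and suppose that $c_0w^2=c_1x^4+c_2z^4$ has a $k_v$-point.
\begin{enumerate}
\item[(i)] If $v(c_1)\equiv2$ and $v(c_2)\equiv0\pmod4$, then $v(c_0)$ is even.
\item[(ii)] If $v$ is odd, $v(c_0)=v(c_1)=0$, and $v(c_2)=1$, then $v(x)\leq v(z)$ at every $k_v$-point, and $c_0c_1\in k_v^{\times2}$. \qed
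\end{enumerate}
\end{lemma}

The second is a variant of the classical argument of Lind and Reichardt.

\begin{lemma}\label{lem:NoPoints}
Suppose that $m=\alpha^2-a\beta^2$ with $\alpha,\beta\in k$. Let $\pp$ be an odd place at which $m$ is a uniformizer, $a$ is a unit, and $2\alpha$ is a nonsquare unit. Let $u\in k^\times$ have odd valuation at $\pp$, and assume that each place $v\neq\pp$ satisfies one of the following:
\begin{itemize}
\item $u\in k_v^{\times2}$;
\item $v$ is odd, $a,m,u\in\calO_v^\times$, and $\alpha,\beta\in\calO_v$;
\item $v$ is real, and $a,m,\alpha$ are positive at $v$.
\end{itemize}
Then $C(k)=\emptyset$.
\end{lemma}

\begin{proof}
Let $(x:z:w)\in C(k)$, and put $\Lambda:=\alpha x^2-a\beta w-mz^2$. Rescaling the point changes $\Lambda$ by a square. By Lemma~\ref{lem:Valuations}(ii), we may take $x=1$ and $z,w\in\calO_\pp$. Then $(a\beta w)^2\equiv\alpha^2\pmod\pp$. Changing the sign of $w$ if necessary, we get $\Lambda\equiv2\alpha\pmod\pp$. Hence $\Lambda\neq0$ and $(u,\Lambda)_\pp=-1$.

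We claim that $(u,\Lambda)_v=1$ for $v\neq\pp$, contrary to Hilbert reciprocity. In the first case this is clear. In the second, scale the point to be primitive at $v$. Then $\Lambda$ is the inner product of the primitive isotropic vectors $(\alpha,\beta,1)$ and $(x^2,w,z^2)$ for the unimodular form $\langle1,-a,-m\rangle$. Over $\calO_v$ this form is a unit multiple of $X_0X_2-X_1^2$, whose primitive isotropic vectors are unit multiples of vectors $(r^2,rs,s^2)$. The inner product of two of these is a unit times $(rs'-r's)^2$, so $v(\Lambda)$ is even. In the third case, the identity
\[
(\alpha x^2)^2-(a\beta w+mz^2)^2=am(w-\beta z^2)^2
\]
shows that $\Lambda>0$.
\end{proof}

\subsection{The surface~\eqref{eq:Example}}
Take $k=\Q$, $g=1+t^4$, $h=1-3t^2$, $a=2$, $m=161=7\cdot23$, and $T=\{7,23\}$.

The curve $C$ has real points. It has points over $\Q_2$ because $161\equiv1\pmod{16}$ is a fourth power there, and over $\Q_7$ and $\Q_{23}$ because $2$ is a square there. Elsewhere it has good reduction. So $C(\A_\Q)\neq\emptyset$. Condition (1) holds because $gh$ remains separable of degree $6$ modulo every prime other than $2$, $3$, and $5$.

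We check condition (2). The curve $B$ has $j$-invariant $1728$, so it is supersingular at $\ell\in\{7,23\}$. Duplication on $B$ is given by $t\mapsto2ty/(1-t^4)$, so it acts on $\tau=t^2$ by $\tau\mapsto4\tau(1+\tau^2)/(1-\tau^2)^2$. For $\sigma\in\Sigma(\overline{\Q})$, the values of $\tau$ at $\sigma$, $2\sigma$, and $4\sigma$ are
\[
\frac13,\qquad\frac{15}8,\qquad\frac{2^5\cdot15\cdot17^2}{161^2}.
\]
It follows that $t(8\sigma)$ and $t(16\sigma)$ have $\ell$-adic valuation $1$, and that $16\sigma$ lies in the formal group, for which $t$ is a parameter. Let $b\in\Sigma_{\ell^jn}(\overline{\Q})$ lie over $\sigma$, where $\ell\nmid n$. Then $16nb$ is an $\ell^j$-th division point of $16\sigma$. By supersingularity it lies in the formal group, which has height $2$, and so $t(16nb)$ has valuation $\ell^{-2j}$. The field $\Q(\ell^jb)$ is unramified at $\ell$. Therefore $[\Q(b):\Q(\ell^jb)]=\ell^{2j}$, which is (2).

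For condition (3), suppose that $u$ is squarefree and prime to $161$, and that $C_u$ or $C'_u$ is everywhere locally soluble. Lemma~\ref{lem:Valuations}(i) gives $u\in\{\pm1,\pm2\}$, and part (ii) at $7$ gives $u\in\{1,2\}$. The curve $C'_2\colon 2w^2=4x^4+16\cdot161z^4$ has no $\Q_2$-point, by part (i). Thus Theorem~\ref{thm:Criterion} applies.

Now suppose that~\eqref{eq:Fiber} has a rational point, with $t_0,t_1$ coprime integers. An odd prime dividing $G=t_0^4+t_1^4$ is $1$ modulo $8$, so it does not divide $161H$. By Lemma~\ref{lem:Valuations}(i), it divides $G$ to an even power. Hence $t_0^4+t_1^4$ is a square or twice a square, and Fermat's classical descent gives $t\in\{0,\pm1,\infty\}$. The fibers over $\pm1$ and $\infty$ are
\[
-8w^2=4x^4-161z^4\quad\textup{and}\quad-6w^2=x^4-161z^4.
\]
By Lemma~\ref{lem:Valuations}(ii), these have no points over $\Q_7$ and $\Q_{23}$, respectively. The fiber over $0$ is $C$. Apply Lemma~\ref{lem:NoPoints} with $(\alpha,\beta)=(13,2)$, $\pp=7$, and $u=-7$. Here $26$ is not a square modulo $7$, and $-7$ is a square in $\Q_2$ and $\Q_{23}$. So $C(\Q)=\emptyset$, and therefore $X(\Q)=\emptyset$.

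\subsection{Parameters over an arbitrary number field}\label{sec:Parameters}

\subsubsection*{The polynomial $g$}
We take $g=1+ct^2+et^4$ and put $\Delta:=c^2-4e$, so that $B$ is isomorphic to $y^2=x(x^2-2cx+\Delta)$. Choose distinct odd places $v_1$ and $v_2$, with $v_2$ inert in $k(\sqrt{-1})$ if $-1\notin k^{\times2}$. Start with $c,e$ such that $c$ is a unit at both places and $v_1(e)=v_2(\Delta)=1$. Then $e$ and $\Delta$ are independent modulo squares, and
\begin{equation}\label{eq:Delta}
\pm\Delta\notin k^{\times2},\qquad (-1,\Delta)_{v_2}=-1\ \textup{ if }-1\notin k^{\times2}.
\end{equation}
We have $B(k)[2]\cong\Z/2\Z$, and $B$ has multiplicative reduction at $v_1$. Over $k(B[2])=k(\sqrt e)$ it has no cyclic $4$-isogeny, since none of $\Delta$ and $\pm\sqrt e\,(c\pm2\sqrt e)$ is a square in that field. By a theorem of Klagsbrun~\cite[Thm.~1.1 and the discussion following it]{Klagsbrun}, a curve with these three properties has infinitely many quadratic twists of rank $0$. Only finitely many twists have a rational torsion point of order greater than $2$. Twisting by $d$ replaces $(c,e)$ by $(dc,d^2e)$, which preserves the square classes of $e$ and $\Delta$. So we may also assume that
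\begin{equation}\label{eq:RankZero}
B(k)=\{(0,\pm1)\}.
\end{equation}
The Galois group of $g$ is dihedral of order $8$, and its commutator subgroup is generated by the involution that changes the sign of every root. We note that
\begin{equation}\label{eq:Norm}
G=\big(t_0^2+\tfrac c2t_1^2\big)^2-\Delta\big(\tfrac12t_1^2\big)^2.
\end{equation}

\subsubsection*{The polynomial $h$}
Let $h$ be the norm of $\prod_{i=1}^\nu(1-\theta_it)$, where $\theta_i\in k(\sqrt\Delta)\setminus k$. Since $B$ has finitely many torsion points of degree at most $4$, we can choose the $\theta_i$ so that $gh$ is separable and $\Sigma$ contains no torsion point. Apply Theorem~\ref{thm:Kummer} to each $\sigma\in\Sigma(\bar k)$ over $\kk(\sigma)$. For large $\ell$, the Galois elements that fix all prime-to-$\ell$ division points of $\sigma$ permute its $\ell^j$-th division points transitively. So the conclusion of condition (2) holds for all large $\ell$.

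Let $S$ be a finite set of places containing those above $2$ and $\infty$, and large enough that $\calO_S$ is principal, $\Delta\in\calO_S^\times$, and every $v\notin S$ satisfies both the first sentence of condition (1) and condition (2). By~\eqref{eq:Norm} and the choice of $h$, we have:
\begin{equation}\label{eq:NoRoots}
\textup{if $v\notin S$ and $\Delta\notin k_v^{\times2}$, then $GH$ has no zero in $\PP^1(\F_v)$.}
\end{equation}

\subsubsection*{The constant $a$}
Let $\Gamma:=\calO_S^\times/\calO_S^{\times2}$. By~\eqref{eq:Delta}, the characters of $\Gamma$ that are trivial on $-1$ and nontrivial on $\Delta$ have common kernel $\{\pm1\}$. So the Chebotarev density theorem gives a nonempty finite set $\calQ$ of places outside $S$ with the following properties: at each of them $-1$ is a square and $\Delta$ is not, and $\pm1$ are the only elements of $\Gamma$ that are squares at all of them. Let $a$ generate the ideal $\prod_{\qq\in\calQ}\qq$ of $\calO_S$.

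\subsubsection*{The constant $m$}
The square class of $a$ is not in $\Gamma$. So in the same way we find a set $\calP$ of places outside $S\cup\calQ$, of odd cardinality, such that at each of them $a$ is a square and $\Delta$ is not, and such that no nontrivial element of $\Gamma$ is a square at all of them.

Next we apply Chebotarev to an element of $G_k$ that is trivial on all abelian extensions and changes the sign of every root of $g$. This gives a place $\pp_1\notin S\cup\calQ\cup\calP$ such that $a$ and $\Delta$ are squares at $\pp_1$, the form $G$ has no zero modulo $\pp_1$, and the ideal $\pp_1$ has a generator $u$ that is a square at every place of $S\cup\calQ\cup\calP$.

Above each place of $\calP\cup\{\pp_1\}$, choose one of the two places of $k(\sqrt a)$. By weak approximation and Dirichlet's theorem for ray classes, there is an element $\mu=\alpha+\beta\sqrt a$ with the following properties:
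\begin{itemize}
\item $\mu$ is totally positive and is close to $1$ at the finite places above $S\cup\calQ$;
\item $\mu$ is a uniformizer at each chosen place and at one further place, which lies over a split place $\pp_2\notin S\cup\calQ\cup\calP\cup\{\pp_1\}$, and $\mu$ is a unit at all other finite places;
\item $\mu$ is not a square at the other place above $\pp_1$, and $-u\Norm(\mu)$ is a square at $\pp_1$.
\end{itemize}
Set $m:=\Norm(\mu)=\alpha^2-a\beta^2$ and $T:=\calQ\cup\calP\cup\{\pp_1,\pp_2\}$. Then $m$ is a fourth power at $S\cup\calQ$, a uniformizer at $\calP\cup\{\pp_1,\pp_2\}$, and a unit elsewhere. Since $\#\calP$ is odd, reciprocity for $(\Delta,m)$ shows that $\Delta$ is not a square at $\pp_2$. Since $(u,m)_{\pp_1}=(u,-u)_{\pp_1}=1$, reciprocity for $(u,m)$ shows that $u$ is a square at $\pp_2$.

\subsection{Verification}
The curve $C$ has local points at $S\cup\calQ$, where $m$ is a fourth power, and at $\calP\cup\{\pp_1,\pp_2\}$, where $a$ is a square. Elsewhere it has good reduction. Conditions (1) and (2) hold by construction. For condition (3), let $u'$ have even valuation at $T$, and suppose that $C_{u'}$ or $C'_{u'}$ is everywhere locally soluble. Lemma~\ref{lem:Valuations}(i) shows that $u'\in\Gamma$, and part (ii) shows that $u'$ is a square at every place of $\calP$. Hence $u'=1$. By Theorem~\ref{thm:Criterion}, $X(\A_k)^{\et,\Br}\neq\emptyset$.

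Suppose that~\eqref{eq:Fiber} has a $k$-point, with $t_0,t_1$ coprime in $\calO_S$. At the places of $T$, the value $G$ is a unit, by~\eqref{eq:NoRoots} and the choice of $\pp_1$. At places outside $S\cup T$ it has even valuation, by Lemma~\ref{lem:Valuations}(i). So its square class lies in $\Gamma$. At $\qq\in\calQ$, the coefficient $aGH$ is a uniformizer, so a primitive point satisfies $G^2x^4\equiv mz^4\pmod\qq$. Since $m$ is a fourth power and $-1$ is a square at $\qq$, the value $G$ is a square at $\qq$. Therefore $G\in\pm k^{\times2}$. By~\eqref{eq:Norm} we have $(G,\Delta)_{v_2}=1$, so $G\in k^{\times2}$ by~\eqref{eq:Delta}. Now~\eqref{eq:RankZero} gives $t=0$, and the point lies on $C$.

Finally, $2\alpha$ is the trace of $\mu$, so it is a nonsquare unit at $\pp_1$. Lemma~\ref{lem:NoPoints}, applied to $\pp_1$ and $u$, gives $C(k)=\emptyset$. Hence $X(k)=\emptyset$. \qed

\section{Proof of Theorem~\ref{thm:Ruled}}\label{sec:ProofRuled}

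\subsection{Existence of the base curve}
The abelianization of $\SL_2(\Zhat)$ is generated by a unipotent matrix, which fixes a primitive vector. So the commutator subgroup $\SL_2(\Zhat)'$ is transitive on primitive vectors, and it suffices to find a curve of positive rank whose adelic Galois image contains $\SL_2(\Zhat)'$. Over $\Q$, the curve $y^2+y=x^3-x$ has rank $1$ and image of index $2$ in $\GL_2(\Zhat)$~\cite[\S5.5]{Serre}. Over any other number field, there is an elliptic curve whose image contains $\SL_2(\Zhat)$~\cite{Zywina}. Some quadratic twist of it has positive rank, and twisting does not change the commutator subgroup of the image.

\subsection{Division polynomials}
Let $A$ be as in the theorem. Fix a short Weierstrass equation for $A$, and a finite set $S$ of places, containing those above $2$ and $\infty$, outside of which the equation is integral with good reduction. Let $\zeta=x/y$, a local parameter at the origin $O$. If a function $f$ has even order at $O$, we write $f(O)$ for its leading coefficient with respect to $\zeta$.

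Let $\psi_n$ be the $n$-th division polynomial~\cite[Ex.~3.7]{Silverman}. It has simple zeros along $A[n]\setminus\{O\}$ and leading term $n\zeta^{1-n^2}$ at $O$, and it satisfies
\begin{equation}\label{eq:Psi}
\psi_{nn'}(Q)=\psi_n(n'Q)\,\psi_{n'}(Q)^{n^2},\qquad\psi_{2n+1}=\psi_{n+2}\psi_n^3-\psi_{n-1}\psi_{n+1}^3.
\end{equation}

\begin{lemma}\label{lem:Psi}
Let $v\notin S$ and $Q\in A(k_v)\setminus\{O\}$, and let $\equiv$ denote congruence modulo $v$.
\begin{enumerate}
\item[(i)] If $Q\equiv O$, then $\zeta(Q)^{n^2-1}\psi_n(Q)\equiv n$.
\item[(ii)] If $Q\not\equiv O$, then $v(\psi_n(Q))$ equals $v(\zeta(nQ))$ when $nQ\equiv O$, and is $0$ otherwise.
\item[(iii)] If $Q\not\equiv O$ and $n-1$ is divisible by $4\,\#A(\F_v)$, then $\psi_n(Q)\in\calO_v^{\times2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $\zeta^{n^2-1}\psi_n\in\calO_v[[\zeta]]$. Part (ii) holds because $x\circ[n]=\phi_n/\psi_n^2$ for a polynomial $\phi_n$ having no common zero with $\psi_n$ modulo $v$. For (iii), write $n=4j+1$ and evaluate at $Q$ modulo $v$. As $\psi_j$ and $\psi_{2j}$ vanish, \eqref{eq:Psi} gives $\psi_{2j+1}=-\psi_{j-1}\psi_{j+1}^3$ and $\psi_{2j-1}=\psi_{j+1}\psi_{j-1}^3$, and then
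\[
\psi_{4j+1}=-\psi_{2j-1}\psi_{2j+1}^3=(\psi_{j-1}\psi_{j+1})^4\,\psi_{2j+1}^2.
\]
This is a square, and it is nonzero by (ii).
\end{proof}

\subsection{Construction of $W$}
Let $P=P_1,\dots,P_\rho$ be a basis of $A(k)$ modulo torsion. Let $L$ be a finite Galois extension of $\Q$ containing $k(A[2])$ and a ray class field of $k$. We take the latter large enough that every prime of $k$ outside $S$ that splits completely in $L$ has a generator that is a square at all places of $S$.

By Serre's open image theorem~\cite{Serre} and Theorem~\ref{thm:Kummer}, the image of $G_L$ in the group $\prod_\ell(T_\ell A)^\rho\rtimes\GL(T_\ell A)$ is open. So it contains the product of the factors at all large primes $\ell$; we also require large primes not to divide $\#A(k)_{\mathrm{tors}}$. By Chebotarev, there are then infinitely many places $v$, lying over rational primes that split completely in $L$, that satisfy one prescribed condition of the following kinds at each of finitely many large primes $\ell$:
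\begin{itemize}
\item $\ell\nmid\#A(\F_v)$, which holds if Frobenius has no fixed vector in $A[\ell]$;
\item $Q\notin\ell A(\F_v)$, for a given $Q\in A(k)\setminus\ell A(k)$, which holds if Frobenius fixes $A[\ell]$ and moves an $\ell$-th division point of $Q$.
\end{itemize}

Fix distinct large primes $p$ and $s$. Choose a set $\calR=\{\qq_0,\qq_1,\dots,\qq_r,\rr_1,\rr_2\}$ of such places outside $S$, with $r$ odd, so that:
\begin{enumerate}
\item[(R1)] $p\nmid\#A(\F_{\qq_0})$, and each $Q\in A(k)\setminus pA(k)$ is nonzero modulo some $\qq_i$ with $i\geq1$;
\item[(R2)] $s\nmid\#A(\F_{\qq_i})$ for all $i$, and $s$ divides the order of $P$ modulo $\rr_1$ and modulo $\rr_2$;
\item[(R3)] the residue characteristics $q_v$ of the places $v\in\calR$ are large, distinct, and prime to $psN$, where $N:=\prod_{v\in\calR}\#A(\F_v)$.
\end{enumerate}
To obtain (R3), choose the places one at a time. We require each $\#A(\F_v)$ to be prime to the earlier residue characteristics, and each $q_v$ to exceed the earlier group orders. Note that $q_v\nmid\#A(\F_v)$, because this order is even and less than $2q_v$.

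Let $d\in k^\times$ generate the product of the primes in $\calR$ and be a square at all places of $S$. Then $k(\sqrt d)/k$ is ramified exactly at $\calR$. The words \defi{split} and \defi{inert} will refer to this extension.

\begin{lemma}\label{lem:Primes}
There are arbitrarily large distinct rational primes $\ell_0,\dots,\ell_r\equiv1\pmod{4N}$ such that every place of $k$ above them is split, and such that the places of $\calR$ at which $\ell_i$ is not a square are $\rr_1,\rr_2$ if $i=0$, and $\qq_0,\qq_i$ if $i\geq1$.
\end{lemma}

\begin{proof}
Let $L':=L(\mu_{4N})$, which is unramified above each $q_v$. By quadratic reciprocity and Chebotarev, it suffices to find an element of $G_{L'}$ that fixes $\sqrt{\tau(d)}$ for every embedding $\tau\colon k\to L'$, and that changes the sign of $\sqrt{q_v}$ for exactly two prescribed $v\in\calR$. Suppose that $\prod_{v\in J}q_v\cdot\prod_{\tau\in J'}\tau(d)$ is a square in $L'$. The prime $q_v$ splits completely in $k$, and $v$ is the only place above it dividing $d$. So for each pair $(v,\tau)$ there is a place of $L'$ above $q_v$ at which $\tau(d)$ is a uniformizer and the other conjugates of $d$ are units. Hence $v\in J$ if and only if $\tau\in J'$, and $J$ is either empty or all of $\calR$. The prescribed signs have product $1$, so the required element exists by Kummer theory.
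\end{proof}

Choose such primes, larger than $p$, $s$, $\#A(k)_{\mathrm{tors}}$, and $\#A(\F_v)$ for all $v\mid p$ outside $S$. Set
\[
F:=\psi_{\ell_0}\prod_{i=1}^r\frac{\psi_{\ell_i}}{\ell_i},\qquad\Sigma:=\bigcup_{i=0}^rA[\ell_i]\setminus\{O\}.
\]
The function $F$ has simple zeros along $\Sigma$ and a pole of even order at $O$. So there is a smooth projective conic bundle $W\to A$ whose fiber over a point $Q$ is
\[
X_0^2-dX_1^2=F(Q)X_2^2.
\]
Since $\overline{W}$ is birational over $\overline{A}$ to $\overline{A}\times\PP^1$, the map $W\to A$ induces an isomorphism on geometric fundamental groups. For $v\in\calR$ and $Q\in A(k_v)$, Lemma~\ref{lem:Psi} gives
\begin{equation}\label{eq:Symbol}
(d,\psi_{\ell_i}(Q))_v=\begin{cases}(d,\ell_i)_v&\textup{if }Q\equiv O\pmod v,\\1&\textup{otherwise.}\end{cases}
\end{equation}
As $r$ is odd, this determines the soluble fibers at these places:
\begin{equation}\label{eq:Soluble}
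W_Q(k_v)\neq\emptyset\iff\begin{cases}Q\equiv O\pmod v&\textup{if }v\in\{\qq_0,\dots,\qq_r\},\\Q\not\equiv O\pmod v&\textup{if }v\in\{\rr_1,\rr_2\}.\end{cases}
\end{equation}

\subsection{Rational points}

\begin{prop}
We have $W(k)=\emptyset$.
\end{prop}

\begin{proof}
Suppose that the fiber over $R\in A(k)$ has a $k$-point. By~\eqref{eq:Soluble}, the point $R$ is nonzero and reduces to $O$ modulo $\qq_0$, so it has infinite order. Write $R=p^jQ$ with $Q\in A(k)\setminus pA(k)$. By (R1), the point $Q$ is zero modulo $\qq_0$ and nonzero modulo some $\qq_i$. Put $\ell:=\ell_i$ and consider the symbols $(d,\psi_\ell(Q))_v$.

By~\eqref{eq:Symbol}, the symbol is $-1$ at $\qq_0$ and $1$ at the other places of $\calR$. It is $1$ at split places. Let $v$ be inert, so that $v\notin S$ and $v\nmid\ell_0\cdots\ell_r$. By Lemma~\ref{lem:Psi}, the valuation $v(\psi_\ell(Q))$ is even, except possibly when $Q$ has order $\ell$ modulo $v$. In that case $v\nmid p$, by the size of $\ell$, and $R$ also has order $\ell$ modulo $v$. Therefore
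\[
v(\psi_\ell(Q))=v(\zeta(\ell Q))=v(\zeta(\ell R))=v(\psi_\ell(R))=v(F(R)).
\]
This is even, because the fiber over $R$ has a $k_v$-point. So the symbol is $-1$ at exactly one place, contrary to Hilbert reciprocity.
\end{proof}

\subsection{A point of the \'etale-Brauer set}
Regard $\Z_s$ as a direct factor of $\Zhat$. For $\lambda\in\Z_s^\times$, define $e(\lambda)\in A(\A_k)$ by taking $\lambda P$ in the profinite group $A(k_v)$ at finite places, and $O$ at archimedean places. Each finite component lies in a pro-$s$ subgroup. By (R2) and (R3), the component at each $\qq_i$ is $O$, and the components at $\rr_1$ and $\rr_2$ have nonzero reduction.

For $M\geq3$, let $\Psi_M:=\prod_{\delta\mid M}\psi_{M/\delta}^{\mu(\delta)}$, where $\mu$ is the M\"obius function. This function has simple zeros at the points of order $M$, and a pole of even order at $O$. The value $\Psi_M(O)$ is $\ell$ if $M$ is a power of a prime $\ell$, and is $1$ otherwise.

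\begin{lemma}\label{lem:Product}
Let $M$ be prime to $s$ and divisible by some $\ell=\ell_i$, and let $e=e(\lambda)$. Then $(d,\Psi_M(e_v))_v=1$ for all $v\notin\{\qq_0,\dots,\qq_r\}$, and $\prod_v(d,\Psi_M(e_v))_v=1$.
\end{lemma}

\begin{proof}
We have $\Psi_M(O)\in\{1,\ell\}$. The symbol is $1$ at split places. Let $v$ be inert. If $e_v=O$, then $\Psi_M(e_v)$ is a unit. If $e_v\neq O$ reduces to $O$, then $v\mid s$, and $\Psi_M(e_v)$ has even valuation by Lemma~\ref{lem:Psi}(i). Otherwise the reduction of $e_v$ is nonzero of $s$-power order, and $\Psi_M(e_v)$ is a unit by Lemma~\ref{lem:Psi}(ii).

Let $v\in\{\rr_1,\rr_2\}$. Since $\ell\mid M$, the function $\Psi_M$ is a product of ratios $(\psi_{\ell n}/\psi_n)^{\pm1}$ with $n\mid M$. By~\eqref{eq:Psi}, the value of $\psi_{\ell n}/\psi_n$ at $e_v$ is $\psi_\ell(ne_v)\psi_n(e_v)^{\ell^2-1}$. This is a square by Lemma~\ref{lem:Psi}(iii).

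Finally, $e_v=O$ at the places $\qq_0,\dots,\qq_r$, and $\ell$ is a nonsquare at an even number of them.
\end{proof}

By~\eqref{eq:Soluble} and Lemma~\ref{lem:Product} with $M=\ell_i$, the fiber of $W$ over each component of $e(1)$ has a local point. Choose $w\in W(\A_k)$ lying over $e(1)$. The next proposition completes the proofs of Theorems~\ref{thm:Ruled} and~\ref{thm:Main}.

\begin{prop}
We have $w\in W(\A_k)^{\et,\Br}$.
\end{prop}

\begin{proof}
We apply Lemma~\ref{lem:Tower}. Write $n=s^jn'$ with $s\nmid n'$, and let $\lambda:=1/n'\in\Z_s^\times$. Choose an even integer $c\equiv\lambda\pmod{s^j}$, and let $\theta\colon A\to A$ be the map $Q\mapsto s^jQ+cP$. Let $W_n$ be the pullback of $W$ along $[n']\circ\theta$, which sends $Q$ to $nQ+n'cP$.

The element $\omega:=(\lambda-c)/s^j$ lies in $2\Zhat$. Define $\tilde e\in A(\A_k)$ by taking $\omega P$ at the finite places, and a point of $\theta^{-1}(O)$ in the identity component of $A(k_v)$ at the archimedean places. Then $\theta(\tilde e)=e(\lambda)$ and $n'e(\lambda)=e(1)$, so $\tilde w:=(w,\tilde e)$ is an adelic point of $W_n$ above $w$. Modulo archimedean identity components, $\tilde e$ is a limit of even multiples of $P$. Hence it is orthogonal to $\Br A$.

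The degenerate fibers of $W_n$ lie over $\theta^{-1}([n']^{-1}\Sigma)$. By the hypothesis on $A$, each closed point of $[n']^{-1}\Sigma$ is the zero locus of some $\Psi_M$, with $M$ as in Lemma~\ref{lem:Product}. Since $s$ is large, the group $\Gal(\bar k/k(A_{\mathrm{tors}}))$ is transitive on each fiber of $\theta$ over a torsion point. So each closed point of $\theta^{-1}([n']^{-1}\Sigma)$ is the zero locus of some $\Psi_M\circ\theta$.

Let $\calA\in\Br W_n$. The generic fiber of $W_n$ is a conic, so $\calA$ is the pullback of a class in $\Br\kk(A)$. This class is unramified at the points with smooth fiber. At any other closed point its residue becomes trivial on adjoining $\sqrt d$, so the residue is $0$ or the class of $d$. By purity, it is therefore the sum of a class in $\Br A$ and of quaternion classes $(d,\Psi_M\circ\theta)$. The point $\tilde e$ is orthogonal to each of the latter by Lemma~\ref{lem:Product}. Thus $\tilde w\in W_n(\A_k)^{\Br}$.
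\end{proof}

\end{document}
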